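\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title{Exponential sums divisible by a power of $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Exponential sum, $p$-adic estimate, lacunary polynomial, closed positive current}
\subjclass{Primary 11L07, 11T23, 11T06, 32U40}
\begin{abstract}
A sum of $p$-th roots of unity with bounded integer coefficients that is divisible by a fixed positive power of $p$ comes from a covering of the line of bounded degree and genus. In particular, it has square-root cancellation.
\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$ and a nontrivial additive character $\Psi$ of ${\bf F}_p$, and let ``ord'' be the valuation of ${\bf Q}(\zeta_p)$ with ${\rm ord}\;p=1$. A function $\varphi:{\bf F}_p\rightarrow{\bf Z}$ gives rise to the sum
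\begin{equation}
S(\varphi)=\sum_{a\in{\bf F}_p}\varphi(a)\Psi(a).
\end{equation}
If $\varphi(a)$ counts the solutions of $P(x)=a$, where $P$ is a polynomial of degree $d$ with $0<d<p$, then
\[ {\rm ord}\;S(\varphi)\geq 1/d \qquad\text{and}\qquad |S(\varphi)|\leq(d-1)\sqrt p. \]
The first inequality is the simplest case of the Newton polygon bound of Adolphson and Sperber \cite[Theorem 4.3]{AS}, and the second is Weil's. In \cite[section 5]{AS} the $p$-adic estimate is used in proving the archimedean one, but both rest on the cohomology attached to $P$.

We prove here that, for bounded $\varphi$, the $p$-adic estimate by itself forces the existence of the geometry. Call $\varphi$ a {\it Frobenius function of complexity at most $C$} if there are a Galois extension $L/{\bf F}_p(x)$, of degree and genus at most $C$, and a class function $\Theta$ on its Galois group, such that $\varphi(a)=\Theta({\rm Frob}_a)$ for all but at most $C$ elements $a\in{\bf F}_p$.

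\begin{theorem}\label{A}
For every integer $H\geq1$ and every $\epsilon>0$ there is a constant $C$, independent of $p$, with the following property. If $|\varphi|\leq H$ and ${\rm ord}\;S(\varphi)\geq\epsilon$, then $\varphi$ is a Frobenius function of complexity at most $C$, and
\[ |S(\varphi)|\leq C\sqrt p. \]
If moreover ${\rm ord}\;S(\varphi)<1$, then ${\rm ord}\;S(\varphi)$ is within $C/p$ of a rational number of denominator at most $C$.
\end{theorem}

Nothing algebraic is assumed about $\varphi$. It may be the characteristic function of an arbitrary set. The $p$-adic hypothesis amounts to a bound on the degree of the polynomial that interpolates $\varphi$ modulo $p$, and we obtain Theorem \ref{A} from a description of these polynomials.

\begin{theorem}\label{B}
For every $H$ and $\epsilon$ there is a constant $C$ with the following property. Suppose that $f\in{\bf F}_p[x]$ has degree at most $(1-\epsilon)p$, and that $f(a)\in\{0,1,\ldots,H\}$ for all but at most $H$ elements $a\in{\bf F}_p$. Then there is a Galois extension $L/{\bf F}_p(x)$, of degree and genus at most $C$, in which
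\begin{equation}\label{form}
f=\sum_{i\leq C}a_ib_i^{\,p},
\end{equation}
where the functions $a_i,b_i\in L$ have degree at most $C$. The function $a\mapsto f(a)$ is a Frobenius function of complexity at most $C$. If $f\neq0$, then $(\deg f)/p$ is within $C/p$ of a rational number of denominator at most $C$.
\end{theorem}

Apply this to the characteristic function of a set, with its value at $0$ altered so that the sum of all its values is zero in ${\bf F}_p$. This gives the following.

\begin{corollary}
If $A\subseteq{\bf F}_p$ and $\sum_{a\in A}a^j=0$ for $1\leq j\leq\epsilon p$, then the characteristic function of $A$ is a Frobenius function whose complexity is bounded in terms of $\epsilon$.
\end{corollary}

The earlier classifications known to us concern degrees near the least possible one. R\'edei \cite{RE} determined the fully reducible lacunary polynomials with the largest gaps. The sets in the corollary are studied by Nica \cite{NI}. Bir\'o \cite{BI} showed that, with explicit exceptions, a polynomial taking two values on ${\bf F}_p^{\times}$ has degree at least $3(p-1)/4$. For such polynomials, Theorem \ref{B} shows that the limits of $(\deg f)/p$ as $p\to\infty$ are rational and accumulate only at $1$. Polynomials of degree $(p\pm1)/2$ whose values sum to $p$ are treated in \cite{KMNS,MS}. Our theorems cover every $\epsilon>0$. The constants are ineffective, and the boundedness of $\varphi$ excludes the fiber counts of most polynomials in several variables.

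The proof begins by showing that $f$ satisfies an algebraic differential equation of bounded size over ${\bf F}_p(x,x^p)$. The idea of extracting a differential equation from such data is due to Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BC}, in their work on Reed--Solomon codes (see also \cite{JE}). We need a relation of a special shape, and derive it in section 3 from Giambelli's formula.

Most of the work goes into showing that the equation has order zero. We pass to characteristic zero and suppose the order is positive. In section 4 we construct a closed positive current on the space of initial conditions, using the variational argument of Yuan \cite{YU}. This current stands in for the curve we are looking for. In sections 5--7 we show that the solutions it carries have only algebraic singularities on their circles of convergence. Here we adapt the proofs of Rad\'o's removability theorem and of Szeg\H{o}'s theorem \cite{SZ} on power series with finitely many distinct coefficients. In section 8 we deduce that the solutions are algebraic.

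\section{Preliminaries}

We may take $\epsilon$ rational and less than $1$. Put
\[ \theta=1-\epsilon,\qquad {\mathcal L}=\{0,\ldots,H\},\qquad \Lambda(y)=\prod_{i\in{\mathcal L}}(y-i). \]
Suppose Theorem \ref{B} is false. Choose a sequence of pairs $(p,f)$ whose $n$-th term violates it for $C=n$. Then $p\to\infty$. Fix a nonprincipal ultrafilter, and let $k$ be the ultraproduct of the fields ${\bf F}_p$. It has characteristic zero and the cardinality of the continuum.

In the ultraproduct of the fields ${\bf F}_p(x)$, let ${\mathcal R}$ be the subfield of elements of degree $O(p)$. It contains $f$, the element $u=x^p-x$, and the rational function field $K=k(x,u)$. The derivation $\partial=d/dx$ satisfies $\partial u=-1$, and its field of constants is $k(x^p)\subset K$. For $v\in{\mathcal R}$ we write $v_j=\partial^jv/j!$.

Let ${\rm dg}\,v$ be the limit of $p^{-1}$ times the order of the pole of $v$ at infinity. On $K$ this is the degree in $u$. Define the height $h$ of a point of ${\bf P}^n({\mathcal R})$ as the limit of $p^{-1}$ times the degree of the corresponding map ${\bf P}^1\to{\bf P}^n$. Let ${\mathcal P}\subset{\mathcal R}$ be the $k(x)$-algebra generated by the sequences of polynomials. It is stable under $\partial$, and its nonzero elements have ${\rm dg}\geq0$. A point with coordinates in ${\mathcal P}$ has height at most the largest dg of its coordinates.

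Set $w=\Lambda(f)/u$ and $G=f/u$. By hypothesis,
\begin{equation}\label{deg}
f_j,w_j\in{\mathcal P},\qquad {\rm dg}\,f_j\leq\theta,\qquad {\rm dg}\,w_j\leq H,\qquad {\rm dg}\,G_j\leq-\epsilon .
\end{equation}

We refer to \cite{BT,DE} for currents and to \cite{RA} for potential theory in the plane. Normalize $dd^c$ so that $dd^c\log|z|$ is the unit mass at $0$. Let $Y\subset{\bf C}^n$ be a smooth affine variety. Let $T$ be a closed positive current of bidimension $(1,1)$ on $Y$, of {\it finite degree}, i.~e., $\int dd^c\log(1+|z|^2)\wedge T<\infty$. ``Almost everywhere'' refers to its trace measure.

A function on an open subset of ${\rm supp}\,T$ will be called {\it psh} if it is locally a uniform limit of smooth plurisubharmonic functions. The Bedford--Taylor calculus for $dd^cW\wedge T$ and $dW\wedge d^cW\wedge T$ applies to such functions and to their differences. We call $\int dW\wedge d^cW\wedge T$ the {\it energy} of $W$.

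Fix a smooth function $\chi:{\bf R}\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By Stokes' formula, the compactly supported functions $\kappa=\chi(B^{-1}\log(1+|z|^2))$ have energy $O(1/B)$, and $\int|dd^c\kappa\wedge T|=O(1/B)$. We may therefore integrate by parts with bounded functions as if $Y$ were compact. For $W\geq0$ psh, put $h_T(W)=\int dd^cW\wedge T$. Then
\begin{equation}\label{mono}
W\leq W'+O(1)\quad\text{implies}\quad h_T(W)\leq h_T(W').
\end{equation}
Indeed, $\max(W,W'-A)-W'$ is bounded, and we may let $A\to\infty$.

Call $T$ {\it extremal} if it spans an extreme ray of the cone of closed positive currents. Suppose that uniformly bounded functions, with energies tending to $0$, converge almost everywhere to $V$. Then $VT$ is closed, by the Cauchy--Schwarz inequality. So if $T$ is extremal, $V$ is constant almost everywhere.

\section{A differential equation}

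Give $G_j$ the weight $j+1$. Let $V_J\subset{\mathcal R}$ be the $K$-span of the monomials in the $G_j$ of weight at most $J$. Let $V'_J$ be the span of those among them whose degree is at most $10H\epsilon^{-1}\sqrt J$.

\begin{lemma}\label{nine}
For $J\geq1$ we have $\dim_KV'_J\geq\frac9{10}\dim_KV_J$.
\end{lemma}

{\it Proof}. Represent $f(a)$ by an integer in $[0,p)$. Put $R=\prod_a(x-a)^{f(a)}$ and $R^*=u^H/R$, so that $\partial R/R=-G$. Let $e_i=R_i/R$ and $e_i^*=R^*_i/R^*$. At a point $a$ with $f(a)\in{\mathcal L}$, these have poles of order at most $f(a)$ and $H-f(a)$ respectively. At the remaining points of ${\bf F}_p$, which are bounded in number, the orders are at most $i$. Hence $u^He_ie_j^*\in{\mathcal P}$.

Regard $\pm G_j$, with suitable signs, as the $(j+1)$-st power sum in the ring of symmetric functions. The $e_i$ are then the elementary symmetric functions. Since
\[ \sum e_i^*t^i=(1-t/u)^H\Bigl(\sum e_it^i\Bigr)^{-1}, \]
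the $(-1)^ie_i^*$ are related to the complete symmetric functions by a unitriangular matrix over ${\bf Z}[1/u]$.

The Schur functions of size at most $J$ span $V_J$. By Giambelli's formula \cite[I.3, Example 9]{MA}, each is a determinant of size at most $\sqrt J$ whose entries are bilinear in the elementary and the complete functions. Let ${\mathcal O}=\{v\in K\mid{\rm dg}\,v\leq0\}$, let $M$ be the ${\mathcal O}$-span of the monomials of weight at most $J$, and put $\nu=H\lfloor\sqrt J\rfloor$. We conclude that $V_J$ has a basis $g_1,\ldots,g_n$ with $g_i\in M$ and $u^\nu g_i\in{\mathcal P}$.

Write $M=M'+M''$, where $M'$ is spanned by the monomials defining $V_J'$ and $M''$ by the others. Then $M'$ is free of rank $n'=\dim V'_J$, and ${\rm dg}\leq-10\nu$ on $M''$. The sums $\sum q_ig_i$, with $q_i\in k(x)[u]$ of degree less than $9\nu$, form a $k(x)$-subspace of $u^{9\nu-1}M$ of dimension $9\nu n$. The quotient
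\[ u^{9\nu-1}M/(u^{-\nu-1}M'+u^{9\nu-1}M'') \]
has dimension at most $10\nu n'$. If $9n>10n'$, some nonzero sum $v$ therefore has ${\rm dg}\,v\leq-\nu-1$. This is impossible, because $u^\nu v\in{\mathcal P}$. \qed

\medskip
Almost all partitions of a large integer $J$ have on the order of $\sqrt J\log J$ parts \cite{EL}. So Lemma \ref{nine} shows that the $G_j$, and hence the $f_j$, are algebraically dependent over $K$. Choose an irreducible polynomial relation over $k$,
\begin{equation}\label{ode}
Q(x,u,f_0,\ldots,f_s)=0,
\end{equation}
with $s$ minimal, and put $Q'=\partial Q/\partial f_s$. Differentiating \eqref{ode} expresses $(Q')^{2j}f_j$ as a polynomial of degree $O(j)$ in $f_0,\ldots,f_s$. Thus ${\mathcal F}=K(f_0,\ldots,f_s)$ is stable under $\partial$, and $\dim V_J$ grows at most polynomially in $J$.

\begin{proposition}\label{rel}
There are $N\geq1$ and nonzero $a,b\in{\mathcal F}$, polynomials of degree at most $N$ in the $f_j$ with coefficients in $k[x,u]$, such that $f^{8N}b=a$.
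\end{proposition}

{\it Proof}. Let $N=\lceil10H\epsilon^{-1}\sqrt{2J}\rceil$. By polynomial growth, there is a $J\geq8N$ with $\dim V_{J+8N}<9\dim V_J$. By Lemma \ref{nine}, the subspaces $G^{8N}V'_J$ and $V'_{J+8N}$ of $V_{J+8N}$ then meet nontrivially. The $G_j$ are $K$-linear in the $f_j$, so it remains only to clear denominators. \qed

\section{Construction of a current}

Let $k'$ be the algebraic closure of $k(x)$ in ${\mathcal F}$, and embed $k'$ in ${\bf C}$. Choose a nonzero $\sigma\in k'[u,f_0,\ldots,f_{s-1}]$ such that $k'[u,f_0,\ldots,f_s,1/\sigma]$ is finite \'etale over $k'[u,f_0,\ldots,f_{s-1},1/\sigma]$ and contains $1/u$ and $1/Q'$. This ring defines a smooth irreducible complex affine variety $Y$ of dimension $s+1$, on which all the $f_j$ and $w_j$ are regular.

A {\it weight} is a function $\ell=\log\max(1,|v^{(1)}|^{r_1},\ldots,|v^{(n)}|^{r_n})$, where the $v^{(i)}$ are regular functions defined over $k'$ and the $r_i$ are positive rationals. It determines a nef ${\bf Q}$-divisor $[\ell]$ on a projective model of $Y$. Intersection numbers of such divisors are the masses on $Y$ of the corresponding products of the currents $dd^c\ell$. Let $\ell_u=\log^+|u|$, and let $\ell_0$ be the weight of a system of affine coordinates.

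A {\it height} is a nonnegative additive function $h'$ of weights such that $h'(\ell)\geq h'(\ell')$ whenever $[\ell]-[\ell']$ is big. Bigness gives
\begin{equation}\label{big}
n\ell'+\log|q|\leq n\ell+O(1)
\end{equation}
for some $n\geq1$ and some regular function $q\neq0$ defined over $k'$. The function $h$ of section 2, applied to the tuple defining $\ell$, is a height. Indeed, \eqref{big} is expressed by homogeneous equations of integral dependence with coefficients in $k'$, and these coefficients are sequences of rational functions of bounded degree. We have $h(\ell_u)=1$.

{\it From here until Proposition $\ref{zero}$ we assume that $s\geq1$.} For $\xi\in Y$ put
\[ f(t,\xi)=\sum f_j(\xi)t^j,\qquad w(t,\xi)=\sum w_j(\xi)t^j. \]
These series satisfy all the differential relations of $f$ and $w$, with $x$ and $u$ replaced by $x+t$ and $u(\xi)-t$. In particular,
\begin{equation}\label{lab}
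\Lambda(f(t,\xi))=(u(\xi)-t)\,w(t,\xi).
\end{equation}
Let $\rho(\xi)$ be the radius of convergence of the pair. Cauchy's existence theorem for \eqref{ode} gives $\log\max(|f_j|,|w_j|)\leq Cj(1+\ell_0)$ for $j\geq1$. The upper regularization $g$ of $\log^+(1/\rho)$ is thus plurisubharmonic and locally bounded. Define
\[ T_0=(dd^cg)^s,\qquad \omega=\tfrac12dd^c\log(1+|u|^2). \]
Neither $T_0$ nor any $dd^c\ell\wedge T_0$ charges pluripolar sets \cite{BT}.

\begin{lemma}\label{pos}
The measure $\omega\wedge T_0$ is not zero.
\end{lemma}

{\it Proof}. Fix a fiber $Y_u$ of $u$, and a point $\xi\in Y_u$ with $b(\xi)\neq0$. For $r<e^{-g(\xi)}$, let $m(r)$ be the mean of $\log^+|f(t,\xi)|$ on $|t|=r$. Let $r<r'<e^{-g(\xi)}$. The inequalities of Harnack and Cauchy, applied on discs of radius $(r'-r)/3$, bound the mean on $|t|=r$ of $\log^+$ of the largest of finitely many derivatives of $f$ by $2m(r')+C\log(2/(r'-r))$.

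By Proposition \ref{rel}, $8N\log^+|f|\leq\log^+|a|+\log^+|b|-\log|b|$. Taking means gives
\[ 8N\,m(r)\leq4N\,m(r')+C\log\frac2{r'-r}-\log|b(\xi)|. \]
Iterate this along the radii $e^{-g(\xi)}(3/4-2^{-i-2})$, $i\geq0$. We find
\[ m(e^{-g(\xi)}/2)\leq C(1+g(\xi))-(4N)^{-1}\log|b(\xi)|. \]
Cauchy's inequality now gives $c_1,c_2>0$ such that, on $Y_u$,
\[ g\geq c_1\log^+\max_{j<s}|f_j|+c_2\log|b|-O(1). \]

For small $\eta>0$, the plurisubharmonic function $\psi=c_2\log|b|+\eta\log|\sigma|$ therefore has $\psi-g\to-\infty$ at infinity on $Y_u$. If $(dd^cg|_{Y_u})^s=0$, the comparison principle gives $\psi+A\leq g$ for every constant $A$, so $b$ vanishes on $Y_u$. This happens for only finitely many $u$. Since $\omega\wedge T_0$ is the integral of the measures $(dd^cg|_{Y_u})^s$ against $\omega$, the lemma follows. \qed

\medskip
Call a current $T$ of finite degree {\it admissible} if $h_T(\ell_u)=1$ and, for all $n$,
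\begin{equation}\label{adm}
\begin{split}
h_T(\log\max(1,|u|^\theta,|f_0|,\ldots,|f_n|))&=\theta,\\
h_T(\log\max(1,|u|^H,|w_0|,\ldots,|w_n|))&=H.
\end{split}
\end{equation}

\begin{proposition}\label{ext}
If $X\subset Y$ is null for $\omega\wedge T_0$, then there is an extremal admissible current $T$ such that $X$ is null for $\omega\wedge T$.
\end{proposition}

{\it Proof}. Consider the weights $\log\max_{i\leq j\leq i'}(1,|f_j|^{1/j},|w_j|^{1/j})$. They have height at most $H/i$, by \eqref{deg}. Let $i'\to\infty$ and then $i\to\infty$, and apply the monotone convergence theorems of \cite{BT}. We obtain weights $g_n\leq C(1+\ell_0)$ with $h(g_n)\to0$ and $(dd^cg_n)^s\to T_0$.

Put $\iota(\ell)=\lim[\ell]\cdot[g_n]^s$, the limit being taken along an ultrafilter. Then $h_{T_0}\leq\iota<\infty$. So $T_0$ has finite degree, and $\iota(\ell_u)>0$ by Lemma \ref{pos}.

Suppose $\iota(\ell)>\iota(\ell')$. Siu's criterion \cite[Theorem 2.2.15]{LA} says that a difference $A-B$ of nef divisors is big if $A^{s+1}>(s+1)A^s\cdot B$. The intersection numbers of $[g_n]$, $[\ell]$, $[\ell']$ are bounded independently of $n$. Hence $[g_n]+\delta[\ell]-\delta[\ell']$ is big for one small rational $\delta>0$ and infinitely many $n$. Every height $h'$ with $h'(g_n)\to0$ therefore satisfies $h'(\ell)\geq h'(\ell')$. Comparing $\ell$ with rational multiples of $\ell_u$, we see that $h'$ is proportional to $\iota$.

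This applies to $h$. It follows that $h_{T_0}(g_n)\leq\iota(g_n)\to0$. Moreover $h_{T_0}$ is a height: given \eqref{big}, apply \eqref{mono} to $\max(n\ell'+\log|q|+A,0)$ and let $A\to\infty$. So $h_{T_0}$ is proportional to $h$. By \eqref{deg}, a multiple of $T_0$ is admissible.

The currents of degree at most $1$ form a compact metrizable cap of the cone of closed positive currents. By Choquet's theorem \cite{PH}, $T_0$ is an integral of extremal currents $T$ of finite degree. By \eqref{mono}, the left sides of \eqref{adm} are at least $\theta h_T(\ell_u)$ and $Hh_T(\ell_u)$ for each of them, so equality holds for almost all of them. Almost all of them give $X$ no mass, and a set of positive measure have $h_T(\ell_u)>0$. Normalize one of these. \qed

\section{Extremal currents}

In sections 5--7, $T$ is an extremal admissible current and $Z$ is its support. Let ${\mathcal H}$ be the space of functions $F$ on $Z$ such that, for every $\eta>0$, some linear combination of the $f_j$ differs from $F$ by at most $\eta(1+|u|)^\theta$. Define ${\mathcal H}'$ in the same way from the $w_j$ and the exponent $H$. A {\it gauge} is a function
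\[ \Gamma=\frac12\log\biggl(1+\frac{\sum|F_j|^2}{(1+|u|^2)^\theta}\biggr)+\frac12\log\biggl(1+\frac{\sum|F'_j|^2}{(1+|u|^2)^H}\biggr), \]
formed from finitely many $F_j\in{\mathcal H}$ and $F_j'\in{\mathcal H}'$.

\begin{lemma}\label{liou}
Let $\Gamma_n$ be an increasing sequence of gauges. \\
$(1)$ Its limit is finite almost everywhere or infinite almost everywhere. \\
$(2)$ Suppose the limit is finite. Let $W_n\to W$ almost everywhere, with $0\leq W_n\leq C(1+\Gamma_n)$. Suppose that, for each $B$, the function $W_n$ is psh on $\{\Gamma_n<B\}$ for all large $n$. Then $W$ is constant almost everywhere.
\end{lemma}

{\it Proof}. Put $\lambda=\theta+H$. By \eqref{mono} and \eqref{adm}, the measure $\alpha=dd^c\Gamma_n\wedge T$ has total mass $0$, and $\alpha+\lambda\omega\wedge T\geq0$. Take a smooth convex function $\gamma$ which is zero on $(-\infty,B/2]$ and has slope $1$ on $[3B,\infty)$, with $\gamma'$ and $B\gamma''$ bounded below on $[B,2B]$ by a positive absolute constant. As $\Gamma_n-\gamma(\Gamma_n)$ is bounded,
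\[ \int\gamma'(\Gamma_n)(\alpha+\lambda\omega\wedge T)+\int\gamma''(\Gamma_n)\,d\Gamma_n\wedge d^c\Gamma_n\wedge T=\lambda\int\gamma'(\Gamma_n)\,\omega\wedge T\leq\lambda\delta_B, \]
where $\delta_B\leq1$ is the mass of $\omega\wedge T$ on $\{\lim\Gamma_n>B/2\}$. Hence $\kappa=\chi(\Gamma_n/B)$ has energy $O(\delta_B/B)$, and $\int|dd^c\kappa\wedge T|=O(\delta_B/B)$. Letting $n\to\infty$ and then $B\to\infty$ proves (1).

In case (2) we have $\delta_B\to0$, and for large $n$
\[ \int\kappa\,dd^cW_n\wedge T=\int W_n\,dd^c\kappa\wedge T=O(\delta_B). \]
Integrate the identity $e^{-W_n}dW_n\wedge d^cW_n=dd^ce^{-W_n}+e^{-W_n}dd^cW_n$ against $\kappa T$. This shows that $\kappa e^{-W_n}$ has energy $O(\delta_B)$. So $e^{-W}$ is constant. \qed

\medskip
The next result turns pointwise convergence into uniform convergence.

\begin{proposition}\label{unif}
Let $t_0\in{\bf C}$. Suppose the formal series $\sum F_j(t-t_0)^j$ and $\sum F'_j(t-t_0)^j$, with $F_j\in{\mathcal H}$ and $F'_j\in{\mathcal H}'$, satisfy $\eqref{lab}$. Then the radius of convergence of the pair is almost everywhere equal to a constant $d$. For $0<r<r'<d$ we have on $Z$
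\begin{equation}\label{bd}
|F_j|\leq Cr^{-j}(1+|u-t_0|/r)^\theta,
\end{equation}
where $C$ depends only on $H$, $\epsilon$, and $r'/r$. Also $F'_j=O(r^{-j}(1+|u|)^H)$.
\end{proposition}

{\it Proof}. The first assertion follows from Lemma \ref{liou}(1). To simplify notation, take $t_0=0$. Choose $r''\in(r',d)$, and form $\Gamma_n$ from the $(r'')^iF_i$ and $(r'')^iF_i'$ with $i\leq n$.

Put $\Sigma_n=\sum_{i\leq n}F_iu^i$. The truncations of order $n$ satisfy \eqref{lab} modulo $t^{n+1}$. On the set where $\Gamma_n<B$ and $|u|\leq r'$, they are bounded independently of $n$ on a disc of radius greater than $r'$. Schwarz's lemma at $t=u$ then shows that $\Lambda(\Sigma_n)$ is uniformly small there. So $|\Sigma_n|\leq H+1$ on this set for large $n$.

Fix $j$ and $\eta\in\{\epsilon,\epsilon/2\}$, and put
\[ I=r^{j+1}\biggl|\frac{\Sigma_j-\Sigma_n}{u^{j+1}}\biggr|,\qquad O=r^{j+1}\biggl|\frac{\Sigma_j}{u^{j+1}}\biggr|\biggl(\frac{|u|}{\sqrt{rr'}}\biggr)^\eta. \]
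There is a constant $A$, depending only on $H$, $\epsilon$, and $r'/r$, such that on the set above $I\leq\max(A,O)$ near $|u|=r'$ and $O\leq\max(A,I)$ near $|u|=r$. Let $W_n=\log(\max(A,I,O)/A)$, where $I$ is omitted for $|u|>r'$ and $O$ is omitted for $|u|<r$. Lemma \ref{liou}(2) applies, so $W=\lim W_n$ is constant.

The case $\eta=\epsilon$ shows that $\Sigma_j/u^{j+1}=O(|u|^{-\epsilon})$ at infinity. For $\eta=\epsilon/2$ the constant is therefore $0$. The two functions $W$ agree on $|u|<r$, so the constant is $0$ for $\eta=\epsilon$ too. (We use here that $T$ has mass over every open subset of the $u$-line. Indeed, its direct image under $u$ is a closed current of degree zero, hence the constant $1$.) Thus $O\leq A$ for $|u|\geq r$ and $\lim I\leq A$ for $|u|\leq r'$. As $F_j=(\Sigma_j-\Sigma_{j-1})/u^j$, this proves \eqref{bd}.

For $|u|\geq r'$, the bound on $F_j'$ follows from \eqref{lab}, from \eqref{bd} with a slightly larger $r$, and from Cauchy's inequality. For $|u|<r'$, let $M$ be a strict upper bound for $|F_j'|$ near $|u|=2r'$. Apply Lemma \ref{liou}(2) to the function equal to $\log^+(|F_j'|/M)$ for $|u|<2r'$ and to $0$ elsewhere. \qed

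\medskip
In particular, ${\mathcal H}$ and ${\mathcal H}'$ are Banach spaces for the weighted supremum norms, and $(f(t),w(t))$ is holomorphic near $t=0$ with values in ${\mathcal H}\oplus{\mathcal H}'$. Let $\Omega$ be the unramified Riemann surface of this function. We denote a point of $\Omega$ and its image in ${\bf C}$ by the same letter, and write $d(t)$ for the radius of convergence at $t\in\Omega$. By Proposition \ref{unif}, $d(t)$ is also the pointwise radius almost everywhere, and
\begin{equation}\label{growth}
|f(t)|\leq C(1+|u-t|/d(t))^\theta .
\end{equation}

Let $\hat Z$ be the closure of the image of $Z$ under $(u,(f_j),(w_j))$, in the product topology. It is proper over the $u$-line. A function on the part of $\hat Z$ over an open set $U\subset{\bf C}$ is {\it holomorphic over $U$} if it is a uniform limit of polynomials in the coordinates, locally over $U$. We shall use three facts.

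(a) {\it There are probability measures $\mu_u$ on the fibers $\hat Z_u$ with the following property. If $v$ is a tuple of holomorphic functions and $\psi$ is continuous and plurisubharmonic, then the mean $\langle\psi(v)\rangle=\int\psi(v)\,d\mu_u$ is subharmonic in $u$.} For almost all $u$, take the slices of $T$ and integrate by parts. Disc averages of a subharmonic function converge at every point, and this defines $\mu_u$ for the remaining $u$. If $v$ is a single holomorphic function, then $\langle v\rangle$ and $u\langle v\rangle$ are harmonic, so $\langle v\rangle$ is holomorphic.

(b) {\it If $v$ is holomorphic, then $\log\max_{\hat Z_u}|v|$ is subharmonic.} Suppose $|v|<M$ over the boundary of a disc. Lemma \ref{liou}(2) applies to $\log^+(|v|/M)$, extended by zero outside the disc, and gives the maximum principle. Now multiply $v$ by exponentials of polynomials in $u$.

(c) {\it An element $F\in{\mathcal H}$ that vanishes on a set of positive measure is zero.} Take all the $F_j$ equal to $F$ in Lemma \ref{liou}(1).

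Near any $t\in\Omega$, substituting $u$ for the variable in $f$ gives a holomorphic function $c$ over the disc ${\bf D}(t,d(t))$. By \eqref{lab}, $c$ takes its values in ${\mathcal L}$. Write $f_j(t)$ and $G_j(t)$ for the Taylor coefficients at $t$ of $f$ and of $G(t)=f(t)/(u-t)$. Then $G_j(t)$ is holomorphic over $u\neq t$ and is $O(|u|^{-\epsilon})$ at infinity. The difference $G_j(t)-c/(u-t)^{j+1}$ is holomorphic over ${\bf D}(t,d(t))$.

\section{Analytic continuation}

We show that $f$ can be continued wherever $c$ can be continued approximately.

Fix $t$. Let $\Pr_r$ be the average of the measures $\mu_u$ over the circle $|u-t|=r$, and put
\[ \Phi_r(F,a)=\int(\log|F|-a)^+\,d{\Pr}_r. \]
For holomorphic $F$ this is convex in $\log r$. Suppose $F$ is holomorphic over $u\neq t$ and is $O(|u|^{-\epsilon})$ at infinity. Then the circular means of $\langle(\log|F|+\epsilon\log|u-t|-a)^+\rangle$ are convex in the logarithm of the radius and bounded at infinity, hence nonincreasing. For $\varrho<r$ this gives $\Phi_\varrho(F,a)\geq\Phi_r(F,a-\epsilon\log(r/\varrho))$, and so
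\begin{equation}\label{gap}
\epsilon\log(r/\varrho)\,{\Pr}_r(\log|F|>a)\leq\Phi_\varrho(F,a)-\Phi_r(F,a).
\end{equation}

\begin{proposition}\label{cont}
For each $M\geq1$ there is a $\delta>0$ with the following property. Let $t_1\in\Omega$, $|t_1|\leq M$, and $0<r\leq1$. Let $e$ be holomorphic over ${\bf D}(t_1,2r)$, with $|e|\leq M$. Suppose that $|e-c|<1/4$ on $\hat Z_{t_1}$, and that
\[ \mu_u({\rm dist}(e,{\mathcal L})\geq1/4)\leq\delta\qquad\text{for all }u\in{\bf D}(t_1,2r). \]
Then $d(t_1)\geq r/2$.
\end{proposition}

{\it Proof}. We choose $\delta_1$, then $\delta_2$, then $\delta$, each sufficiently small in terms of what precedes it. Constants $C$ are independent of these and of $r$.

By the Bernstein--Walsh theorem there are polynomials $P_n$ with $|P_n-i|\leq C\exp(-n/C)$ on ${\bf D}(i,1/4)$ for $i\in{\mathcal L}$, and with $|P_n(z)|\leq\exp(Cn)$ for $|z|\leq M$. The function $\psi=\langle(P_{n_0}(e)-c)^2\rangle$ is holomorphic on the part of $\Omega$ over ${\bf D}(t_1,2r)$. For $n_0$ large and then $\delta$ small, it satisfies
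\[ |\psi(t_1)|\leq\delta_2,\qquad|{\rm Im}\,\psi|\leq\delta_2,\qquad\mu_t(|e-c|\geq1/4)\leq{\rm Re}\,\psi(t)+\delta_2. \]
Let $\Omega_1$ be the component containing $t_1$ of the set of points over ${\bf D}(t_1,r)$ at which ${\rm Re}\,\psi<\delta_1$. For $t\in\Omega_1$ and $d=\min(d(t),r)$, the function $\psi$ varies by $O(\delta_2)$ on ${\bf D}(t,d/2)$. Hence
\begin{equation}\label{mis}
\mu_u(|e-c|\geq1/4)\leq2\delta_1\qquad\text{for }|u-t|\leq d/2.
\end{equation}

{\it Step 1. There is a subharmonic function $m\not\equiv-\infty$ on $\Omega_1$, bounded above, with $m(t)\to-\infty$ as $d(t)\to0$.}

Let $d=d(t)$ be very small, and put $L=\log(1/d)$. Fix $j\leq s$, and put $\varrho=d^{\sqrt{\delta_1}}$ and $a=(j+2)\sqrt{\delta_1}L$. Choose $n\leq CL$ so that the error of $P_n$ is at most $d^{2j+2}$. Set
\[ F=G_j(t)-\frac{P_n(e)}{(u-t)^{j+1}},\qquad F^0=G_j(t)-\frac{c}{(u-t)^{j+1}}. \]
On the circles of radii $\varrho$ and $r$ about $t$, we have $|F-G_j(t)|\leq\exp(a)$ outside a set of measure $\delta$. On those of radii $d^2$ and $d/2$, we have $|F-F^0|\leq1$ outside a set of measure $2\delta_1$, by \eqref{mis}. On the exceptional sets the differences are at most $\exp(CL)$. In each case, the corresponding values of $\Phi(\cdot,a)$ thus differ by at most $C\delta_1L$.

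Since $F^0$ is holomorphic over ${\bf D}(t,d)$, we get $\Phi_{d/2}(F,a)\geq\Phi_{d^2}(F,a)-C\delta_1L$. By convexity, $\Phi_\varrho(F,a)-\Phi_r(F,a)\leq C\delta_1L$. The same inequality then holds for $G_j(t)$, and \eqref{gap} gives $\Pr_r(\log|G_j(t)|>a)\leq C\sqrt{\delta_1}$. By \eqref{bd}, $\log|G_j(t)|\leq CL$ on the circle of radius $r$. Therefore $\Phi_r(G_j(t),0)\leq C\sqrt{\delta_1}L$. Subharmonicity outside that circle yields
\begin{equation}\label{slow}
\Bigl\langle\log^+\max_{j\leq s}|f_j(t)|\Bigr\rangle\leq C\sqrt{\delta_1}L\qquad\text{for }10M\leq|u|\leq11M.
\end{equation}

Over this annulus, the radius of convergence of $f(\cdot,\xi)$ at $t$ equals $d$ for almost every $\xi$, by Proposition \ref{unif} and \eqref{lab}. Let $Q'(t,\xi)$ be the value of $Q'$ along this solution. Apply Cauchy's existence theorem to the derivative of \eqref{ode}. It bounds the radius below by $\min(1,|Q'|)^2(2+\max_{j\leq s}|f_j(t)|)^{-C}$. Consequently
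\begin{equation}\label{sep}
\log|Q'(t,\xi)|\leq-L/2+C\log\bigl(2+\max_{j\leq s}|f_j(t)|\bigr).
\end{equation}
As $Q'(0,\xi)\neq0$, there is a $t_2\in\Omega_1$ with $Q'(t_2,\xi)\neq0$ for almost all $\xi$. Choose a set $Z'$ carrying half the mass of $\omega\wedge T$ over the annulus, on which $|Q'(t_2,\xi)|$ is bounded below. By \eqref{bd}, \eqref{slow}, and \eqref{sep}, the function $m(t)=\int_{Z'}\log|Q'(t,\xi)|\,\omega\wedge T$ has the required properties.

{\it Step 2. The projection $\Omega_1\to{\bf C}$ is injective.}

Suppose two points of $\Omega_1$ lie over $t$, and let $F$ be the difference of the two values of $G(t)$. By \eqref{mis}, the two functions $c$ agree near $t$ outside a set of $\mu_u$-measure $4\delta_1$. So $\Phi_\varrho(F,a)\leq4\delta_1\log(1/\varrho)+O(1)$ as $\varrho\to0$. By \eqref{gap}, $\Pr_{r'}(F\neq0)\leq4\delta_1/\epsilon<1$ for every radius $r'$. Now (c) gives $F=0$. The same holds at nearby points, so the two germs coincide.

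{\it Step 3. Some circle $|t-t_1|=\varrho$, with $r/2\leq\varrho\leq3r/4$, lies in $\Omega_2=\{t\in\Omega_1\mid{\rm Re}\,\psi<\delta_1/2\}$.}

We now regard $\Omega_1$ as a plane domain. A sequence tending to one of its boundary points inside ${\bf D}(t_1,r)$ has a subsequence along which ${\rm Re}\,\psi\to\delta_1$ or $m\to-\infty$. Sequences of the second kind may be ignored in the maximum principle for bounded harmonic functions, since we can add a small multiple of $m$.

Let $X$ be the complement of $\Omega_2$ in the closed annulus $r/2\leq|t-t_1|\leq3r/4$. Suppose $X$ meets every circle in question. By Beurling's projection theorem \cite[Chapter 3]{AH}, the harmonic measure of $X$ in ${\bf D}(t_1,r)\setminus X$, seen from $t_1$, is at least a positive absolute constant. On $\Omega_2$, however, the maximum principle bounds this harmonic measure by the positive harmonic function $2\,{\rm Re}\exp((\psi-\delta_1/2)/\delta_2)$. That function is arbitrarily small at $t_1$ when $\delta_2$ is small, a contradiction.

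{\it Step 4. The set $X'={\bf D}(t_1,\varrho)\setminus\Omega_1$ is polar.}

Consider the open set of $t\in\Omega_1\cap{\bf D}(t_1,\varrho)$ with ${\rm Re}\,\psi>\delta_1/2$. On it, the harmonic function ${\rm Re}\sin(2\pi(\psi-\delta_1/2)/\delta_1)$ is positive and bounded. It tends to $0$ at the boundary, except where $m\to-\infty$. So this open set is empty. Thus $m\to-\infty$ at every boundary point of $\Omega_1$ in the disc. Extended by $-\infty$ on $X'$, the function $m$ is subharmonic on the disc, which proves the claim.

We can now finish. The function $G_j(t_1)-c/(u-t_1)^{j+1}$ is bounded and holomorphic over the disc minus the compact polar set $X'$. By (b), it obeys the maximum principle there. Let $M_j(\varrho)$ be the maximum of $|G_j(t_1)|$ over $|u-t_1|=\varrho$. There are radii $\varrho'<\varrho$, arbitrarily near $\varrho$, whose circles miss $X'$. For these,
\[ (\varrho/\varrho')^\epsilon M_j(\varrho)\leq M_j(\varrho')\leq M_j(\varrho)+2H(\varrho')^{-j-1}, \]
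where the first inequality is (b) applied outside the smaller circle. Hence $M_j(\varrho)=O((\varrho')^{-j})$. The pointwise radius of convergence at $t_1$ is therefore at least $\varrho$ wherever $|u-t_1|\geq\varrho$. So $d(t_1)\geq\varrho$. \qed

\section{Singularities}

Suppose $d(0)<\infty$, and fix a point of the circle of convergence. In this section we translate $t$ and $u$ so that this point is the origin. Let $I$ be the largest open interval of arguments, containing those that point into the disc of convergence, with the following property: for each compact interval $I'\subset I$, the function $(f,w)$ continues to $\{\arg t\in I',\ 0<|t|\leq r_0\}$ for some $r_0>0$. On such a sector, with $r_0$ small enough, \eqref{growth} gives
\begin{equation}\label{sect}
|f(t)|\leq C(1+|u/t|)^\theta.
\end{equation}

\begin{lemma}\label{all}
We have $I={\bf R}$.
\end{lemma}

{\it Proof}. By symmetry it suffices to rule out $\beta=\sup I<\infty$. Rotate so that $0\in I$ and $\beta<1$. Let $\vartheta=0.99\beta$, and choose $a>0$ with $[-2a,\vartheta+3a]\subset I$. For $0<\alpha<\epsilon$, $|u|<r_0/2$, and $0<\arg u<2\pi$, put
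\[ E_\alpha=\int_0^{r_0}G(t)\,(u/t)^\alpha\,dt. \]
Moving the path to the rays $\arg t=\pm2a$ continues $E_\alpha$ holomorphically to $-a<\arg u<2\pi+a$. It is bounded there, by \eqref{sect}. For $|\arg u|<a$, the residue theorem gives
\[ E_\alpha(ue^{2\pi i})=e^{2\pi i\alpha}(E_\alpha(u)\pm2\pi ic). \]

We first show that $E_\alpha$ has finite energy near $u=0$. Write $\log u=\tau+i\phi$, and let $U=\langle|E_\alpha|^2\rangle$. By (a), $U$ is subharmonic, and
\[ U(\tau,\phi+2\pi)-U(\tau,\phi)={\rm Re}\,\Xi\qquad\text{for }|\phi|<a, \]
where $\Xi$ is bounded and holomorphic. Take a smooth $\chi_1(\phi)\geq0$, supported in $(-a,2\pi+a)$, whose translates by $2\pi{\bf Z}$ sum to $1$. Take a cutoff $\chi_2(\tau)$ equal to $1$ on an arbitrarily long interval, with transitions of fixed shape at its two ends. Integration by parts and the Cauchy--Riemann equations give
\[ \int\chi_1\chi_2\,\Delta U=O(1)-\int_{|\phi|<a}\chi_1''\chi_2\,{\rm Re}\,\Xi=O(1)+\int_{|\phi|<a}\chi_1'\chi_2'\,{\rm Im}\,\Xi=O(1). \]
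Hence the energy of $E_\alpha$ over $A_\varrho=\{\varrho/4<|u|<4\varrho,\ a<\arg u<2\pi-a\}$ tends to $0$ with $\varrho$.

Next we approximate $c$. Take a point of $\hat Z_u$ with $|\arg u-\vartheta|\leq a$, and put $F(z)=f(zu)$ at that point. Then $c=F(1)$. Up to an error tending to $0$ with $u$, the value of $E_\alpha$ is the integral
\[ I_\alpha(F)=\int_{\arg z=-\vartheta}F(z)\,\frac{z^{-\alpha}\,dz}{1-z}, \]
truncated at $|z|=r_0/|u|$. As $u\to0$, all limits of the functions $F$ lie in the set ${\mathcal Q}$ of holomorphic functions on $-\vartheta-a<\arg z<a$ bounded by $C(1+1/|z|)^\theta$. This set is compact, convex, and balanced. The $I_\alpha$ are continuous on it, and they separate its points by uniqueness of the Mellin transform. By the Hahn--Banach theorem, $F\mapsto F(1)$ is a uniform limit on ${\mathcal Q}$ of finite linear combinations of the $I_\alpha$.

Choose $\eta>0$ such that $|\Lambda(z)|\leq2\eta$ implies ${\rm dist}(z,{\mathcal L})<1/4$. We obtain a finite linear combination $e$ of the $E_\alpha$ such that $|e-c|<1/4$ and $|\Lambda(e)|\leq\eta$ for all small $u$ with $|\arg u-\vartheta|\leq a$.

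The function $y=\langle(|\Lambda(e)|-\eta)^+\rangle$ is subharmonic, and it vanishes on this thin sector. Its differential is the direct image of $d(|\Lambda(e)|-\eta)^+\wedge T$. By the Cauchy--Schwarz inequality, its Dirichlet integral on $A_\varrho$ is at most a constant times the energy of $e$ over $A_\varrho$, and so tends to $0$. By Poincar\'e's inequality and subharmonicity, $y(\varrho\,\cdot)\to0$ locally uniformly on $A_1$.

Proposition \ref{cont} now applies, for all small $\varrho$, to the point $t_1$ of modulus $\varrho$ and argument $\vartheta$, with $r=\beta\varrho/10$. It gives $d(t_1)\geq\beta\varrho/20$. This continues $(f,w)$ beyond the argument $\beta$, a contradiction. \qed

\begin{proposition}\label{puis}
For some $N\geq1$, the pair $(f,w)$ is a meromorphic function of $t^{1/N}$ near $t=0$.
\end{proposition}

{\it Proof}. By Lemma \ref{all}, $d(t)\geq|t|/2$ for small $t$ in any fixed range of arguments. So \eqref{sect} holds for such $t$ with a single constant $C$. Take points $\xi_n\in\hat Z_{u_n}$ with $u_n>0$ and $u_n\to0$. A subsequence of the functions $f(u_ne^{2\pi iz},\xi_n)$ converges to an entire function $F$ with
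\[ |F(z)|\leq C(1+e^{2\pi\theta\,{\rm Im}\,z}),\qquad F({\bf Z})\subset{\mathcal L}. \]
By the Paley--Wiener theorem, the frequencies of $F|_{\bf R}$ lie in $[-\theta,0]$.

Since $\theta<1$, the corresponding arc of the unit circle has capacity less than $1$. So some monic polynomial $P$ has $|P|<1$ on a neighborhood of the arc. Apply a high power of $P$ to the shift $z\mapsto z+1$. The resulting operator sends every such $F$ to a function bounded by $1/3$ on ${\bf R}$. If this power has degree $D$, then each integer $F(n)$ is determined by the $D$ preceding ones. Hence the sequence $(F(n))_{n\in{\bf Z}}$ is periodic, with period dividing $N=((H+1)^D)!$.

It follows that, for all small $t>0$, the functions $c$ attached to $t$ and to $te^{2\pi iN}$ agree on $\hat Z_t$, and hence near it. Then $G(te^{2\pi iN})-G(t)$ is holomorphic over all of ${\bf C}$ and tends to $0$ at infinity. By (b) it is zero. So $f$ is single valued in $t^{1/N}$, and it has at most a pole by \eqref{sect}. The same follows for $w$ from \eqref{lab} and (b). \qed

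\section{Proof of Theorems \ref{A} and \ref{B}}

Call $\xi\in Y$ {\it good} if $\rho(\xi)<\infty$ and if, at each point $b$ of its circle of convergence, $F(t,\xi)=(f(t,\xi),w(t,\xi))$ is meromorphic in some root of $t-b$.

\begin{lemma}\label{move}
There are countably many connected open sets $U\subset Y$, each equipped with finitely many holomorphic functions $b_i$, with the following properties. For $\xi\in U$, the $b_i(\xi)$ are singular points of $F(t,\xi)$, and $\rho(\xi)=\min|b_i(\xi)|$. Every good point $\xi_0$ outside a pluripolar set lies in a set $U$ for which all the $b_i(\xi_0)$ are on its circle of convergence.
\end{lemma}

{\it Proof}. Let $\xi$ be good. In its closed disc of convergence, mark the singular points $b_i$, the zeros of $Q'(t,\xi)$, and the point $u(\xi)$. There are finitely many marked points. Enclose them in small disjoint rational discs, and join these to $0$ by rational polygonal paths inside the disc of convergence. Choose $N$ so that $F$ is meromorphic in $(t-b_i)^{1/N}$ on the disc about $b_i$, for every $i$.

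Some derivative of a component of $F$ is unbounded at $b_i$. Hence some power sum $P_i(t,\xi)$ of the $N$ branches of this derivative has a pole at $b_i$, say of order $n_i$. The {\it type} of $\xi$ consists of all these discrete choices, together with the orders of the poles of $F$.

There are countably many types. For each type, discard the points near which the set of points of that type is pluripolar. The discarded points form a pluripolar set. Let $\xi_0$ be a remaining point, and let $U$ be a small connected neighborhood of it. A holomorphic function on $U$ that vanishes at the points of the type of $\xi_0$ vanishes identically.

Along the chosen paths and circles, and on the closed disc of convergence with the small discs removed, the differential equation is nonsingular. So the continuation of $F$ there is holomorphic in $\xi\in U$. It closes up after $N$ turns about $b_i$, and after one turn about each of the other marked points, because it does so at the points of the given type.

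At those points, the moments $\oint P_i(t,\xi)t^n\,dt$ satisfy a minimal linear recurrence with characteristic polynomial $(z-b_i)^{n_i}$. Their Hankel determinant of size $n_i$ is nonzero. Solving for the coefficients of the recurrence therefore extends $b_i$ holomorphically to $U$, after $U$ is shrunk.

The Laurent coefficients of $F$ in $(t-b_i(\xi))^{1/N}$, and those on the other small circles, are contour integrals and are holomorphic in $\xi$. Those that vanish on the given type vanish on $U$. Hence the only singularities of $F$ in the small discs are the points $b_i(\xi)$. These are true singularities, since the Hankel determinants do not vanish. Countably many such $U$ cover the remaining points of each type. \qed

\begin{proposition}\label{zero}
We have $s=0$.
\end{proposition}

{\it Proof}. Suppose $s\geq1$. Then the monomials $x^if^j$, $0\leq i,j\leq n$, are linearly independent over the constants $k(x^p)$. So their Wronskian $W_n$ is a nonzero regular function on $Y$. If $f(t,\xi)$ is algebraic over ${\bf C}(t)$, then $W_n(\xi)=0$ for some $n$.

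On each set $U$ of Lemma \ref{move} we have $g=\max_i\log^+|1/b_i|$. If the map $(u,(b_i))$ has rank at most $s$ throughout $U$, then $\omega\wedge(dd^cg)^s=0$ on $U$. Otherwise its rank is $s+1$ off a proper analytic subset. In both cases, the locus where the rank is at most $s$ is null for $\omega\wedge T_0$. Let $X$ be the union of these loci, the pluripolar set of Lemma \ref{move}, and the zero sets of the $W_n$.

Choose $T$ as in Proposition \ref{ext}, and choose $\xi_0\in Z\setminus X$ with $\rho(\xi_0)=d(0)$. We show that $f(t,\xi_0)$ is algebraic, which contradicts $\xi_0\notin X$. If $d(0)=\infty$, it is constant by \eqref{bd}. Otherwise $\xi_0$ is good, by Proposition \ref{puis}. Take $U$ as in Lemma \ref{move}.

The Banach-valued function $(f,w)$ has no singularity in a punctured neighborhood of $b_i(\xi_0)$. Hence $b_i(\xi)=b_i(\xi_0)$ for all $\xi\in Z$ near $\xi_0$. As $(u,(b_i))$ has rank $s+1$ at $\xi_0$, the set $Z$ is locally contained in a smooth analytic curve. There $T$ is a positive multiple of the current of integration over this curve. By Siu's decomposition theorem \cite[III.8]{DE} and extremality, $T$ is a multiple of the current of integration over an irreducible analytic curve in $Y$. This curve has finite degree, so it is algebraic \cite{ST}.

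Now ${\mathcal H}$ is a finite-dimensional space of rational functions on the smooth completion of this curve, with poles bounded by $\theta$ times the polar divisor of $u$. Since $\theta<1$, an element of ${\mathcal H}$ is determined by its values on a general fiber $u=t$. The values of $f(t)$ on that fiber are integers, and so are locally constant in $t$. By Cramer's rule, $f(t)$ is an algebraic function of $t$. \qed

\medskip
{\it Proof of Theorem $\ref{B}$}. By Proposition \ref{zero}, ${\mathcal F}=K(f)$ is the function field of a curve over $k'$. On a curve, every divisor of positive degree is big, so $h$ is proportional to the degree. By \eqref{deg}, the weights $\log\max(1,|u|^\theta,|f_j|)$ and $\theta\ell_u$ have the same height. Hence $f_j$ has poles only over $u=\infty$. Writing $y=x^p$, we see that every $f_j$ is integral over $k(x)[y]$.

Suppose ${\mathcal F}/K$ were ramified along $y=\beta$, where $\beta$ is algebraic over $k(x)$ and $\partial\beta\neq0$. Then a Puiseux expansion of $f$ in $y-\beta$ would contain a nonintegral exponent. Since $\partial y=0$, each differentiation lowers the least such exponent by exactly $1$. Some $f_j$ would then have a pole along $y=\beta$, which is false.

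So there is a nonempty open set $U\subset{\bf A}^1_k$ such that ${\mathcal F}$ defines a finite \'etale covering of $U\times U$ on which $f$ is regular. In characteristic zero, the geometric fundamental group of a product is the product of the geometric fundamental groups. Hence this covering splits over $\tilde U\times_k\tilde U$, for some finite \'etale Galois covering $\tilde U\to U$. The minimal polynomial of $f$ over $k(x,y)$ thus factors into linear factors over ${\mathcal O}(\tilde U)\otimes_k{\mathcal O}(\tilde U)$.

These data involve finitely many elements of $k$. They therefore descend to ${\bf F}_p$, with bounded degrees, for almost all terms of our sequence in the sense of the ultrafilter. Let $L$ be the function field of a component of the resulting covering. The map $a\otimes b\mapsto ab^p$ is a ring homomorphism to $L$, and it sends $y$ to $x^p$. Applying it to the factorization gives \eqref{form}.

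Let $a\in{\bf F}_p$ be unramified in $L$, and suppose the $a_i$ and $b_i$ have no poles over $a$. If $\sigma$ is the Frobenius element at a place over $a$, then $f(a)$ is the value at that place of $\Phi_\sigma=\sum a_i\sigma(b_i)$. The function $\Lambda(\Phi_\sigma)$ has bounded degree. Either it has a bounded number of zeros, or $\Phi_\sigma$ is a constant in ${\mathcal L}$. Outside a bounded set, therefore, $f(a)$ depends only on the class of $\sigma$.

Finally, extend the constants to $\bar{\bf F}_p$, and let $v$ be a place over $x=\infty$, with ramification index $e$. After a linear change in \eqref{form}, we may assume that the integers $v(b_i)$ are distinct. These and the $v(a_i)$ are bounded. For large $p$ the terms of \eqref{form} then have distinct valuations, so $-e\deg f=pv(b_i)+v(a_i)$ for some $i$.

All the assertions of the theorem thus hold, with a single constant $C$, for infinitely many terms of the sequence. This contradicts the choice of the sequence. \qed

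\medskip
{\it Proof of Theorem $\ref{A}$}. Adding $H$ to $\varphi$ does not change $S(\varphi)$, so we may assume $0\leq\varphi\leq2H$. We may also assume that $p$ is large. Let $\nu$ be the least $j\geq0$ with $\sum\varphi(a)a^j\neq0$ in ${\bf F}_p$, taking $\nu=p-1$ if there is no smaller such $j$. Expanding $S(\varphi)$ in powers of $\Psi(1)-1$ gives
\[ \min({\rm ord}\;S(\varphi),1)=\nu/(p-1). \]
The polynomial $f=\sum_a\varphi(a)(1-(x-a)^{p-1})$ interpolates $\varphi$. Unless it is zero, its degree is $p-1-\nu$. Theorem \ref{B} now gives the first and last assertions.

We may take $\Theta$ bounded by $2H$. Expand it in irreducible characters $\tau$ of ${\rm Gal}(L/{\bf F}_p(x))$; the coefficients are bounded. For large $p$, the extension $L$ is tamely ramified, while the Artin--Schreier character defined by $\Psi$ is wildly ramified at infinity. So the Artin $L$-function of the product of $\tau$ with this character is a polynomial of bounded degree. By Weil's theorem \cite{WE}, its reciprocal roots have absolute value $\sqrt p$. Hence $\sum_a\tau({\rm Frob}_a)\Psi(a)=O(\sqrt p)$, and so $S(\varphi)=O(\sqrt p)$. \qed

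\end{document}
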